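\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{MainCor}[Main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\CN}{\mathcal N}
\newcommand{\CG}{\mathcal G}
\newcommand{\CZ}{\mathcal Z}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\title{Hyperbolicity and SRB measures for hard disks in a box}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37D25, 37C83, 37C40}
\keywords{Hard balls, neutral directions, Lyapunov exponents, SRB measure}

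\begin{abstract}
We consider $N\ge2$ elastic balls, of arbitrary masses and radii, in a convex polytope of $\R^d$. For $d=2$ we prove that the system is completely hyperbolic, so that almost every point lies in the basin of a hyperbolic SRB measure. For $d\ge3$ we prove the same for almost every orbit, except those along which the balls split into groups that occupy disjoint regions forever. The main step shows that if neutral directions exist on a set of positive volume, then the volume of that set is invariant under sliding along them.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
An invariant probability measure is \emph{physical} if its basin, the set of points whose time averages converge to it, has positive volume. The usual source of physical measures is the class of hyperbolic Sinai--Ruelle--Bowen (SRB) measures. Outside uniform hyperbolicity, the general constructions of these measures start by assuming that hyperbolic points have positive volume; see \cite{ABV,AL,Bu,BB}.

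In the Almost Axiom A setting of Alves and Leplaideur \cite{AL}, the derivative satisfies the inequalities of hyperbolicity in the weak sense everywhere, with equality on an exceptional invariant set of neutral points. Weak inequalities say nothing about the size of that set. For a given system, the hard part is often to decide whether neutral behaviour is visible to the volume.

Two classical flows are weakly hyperbolic in a similar way, though they do not fit the definition of \cite{AL}. One is the geodesic flow in nonpositive curvature. For surfaces, its neutral set was recently shown to have zero volume by Rodriguez Hertz, Rodriguez Hertz and Wu \cite{RRW}; see also \cite{Le}. The other is the gas of hard balls, which is the subject of this paper.

On a flat torus the gas is well understood. After the work of Sinai \cite{Si} and of Sinai and Chernov \cite{SC}, Sim\'anyi and Sz\'asz \cite{SS} proved complete hyperbolicity for almost all masses and radii. Sim\'anyi then proved it for all parameters \cite{S02}, and later obtained ergodicity \cite{S13}. Much less is known for the physical model of a gas in a box. Sim\'anyi \cite{S99} proved ergodicity for two balls. To our knowledge, complete hyperbolicity has remained open for three or more disks in a square. The walls destroy the translation symmetry used on the torus, and a general polygon cannot be unfolded to a torus at all.

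We prove complete hyperbolicity for any number of disks in any convex polygon, with no condition on the masses or the radii.

Neutral spaces, and the translations they generate, come from \cite{SC,KSS}. The raising and lowering operators that we use are those of Guillemin and Kazhdan \cite{GK}, which Forni and Moll \cite{FoM} applied to flat cone surfaces. We claim no originality for the strategy of showing that the angular Fourier modes of an invariant function are parallel, which we associate with the recent proof of ergodicity for irrational triangles \cite{OA}. No result of \cite{FoM,OA} is needed. What is new here is to carry out such an argument on the flat surfaces swept out by neutral directions inside a system with positive entropy, and to analyse the corners of these surfaces.

\subsection{Statement of results}
Let $P\subset\R^d$, $d\ge2$, be a compact convex polytope with non-empty interior. It contains $N\ge2$ balls, with centres $q_a$, radii $r_a>0$ and masses $m_a>0$. We put $n=dN$ and give $\R^n$ the inner product $\langle v,w\rangle=\sum_a m_a\,v_a\cdot w_a$.

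The constraints on $q=(q_1,\dots,q_N)$ form a finite family $g_i(q)\ge0$, and the sets $W_i=\{g_i=0\}$ are the \emph{walls}. For each ball $a$ and each facet of $P$ there is a \emph{flat} wall, for which $g_i$ is an affine function of $q_a$. For each pair $a,b$ there is a \emph{round} wall, for which $g_i$ is a positive multiple of $|q_a-q_b|-r_a-r_b$. We normalize so that $|\nabla g_i|=1$. Thus every $g_i$ is convex and $1$-Lipschitz. Let
$$Q=\{g_i\ge0\text{ for all }i\},\qquad Q^\circ=\{g_i>0\text{ for all }i\}.$$
Our only assumption is that $Q^\circ\neq\emptyset$.

The elastic motion of the balls is the billiard flow in $Q$. It preserves the normalized Lebesgue measure $\mu$ on $Q^\circ\times S^{n-1}$. Almost every orbit is \emph{regular}: it is defined for all times, it meets the walls one at a time and transversally, and it has finitely many collisions in bounded time \cite[Chapter 6]{CFS}. Along the regular orbit of $z=(q,v)$, let $O_t$ be the product of the linear reflections performed between times $0$ and $t$. Then $v(t)=O_tv$. For $\xi\in\R^n$ we write $\xi(t)=O_t\xi$.

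\begin{definition}
A vector $\xi$ is \emph{neutral} for $z$ if, at every past or future collision of two balls $a,b$,
\begin{equation}\label{eq-neutral}
\xi_a(t)-\xi_b(t)\in\R\,\big(v_a(t)-v_b(t)\big).
\end{equation}
The neutral vectors form a linear space $\CN(z)$, which contains $v$.
\end{definition}

Condition \eqref{eq-neutral} holds just before a collision if and only if it holds just after.

\begin{definition}
Join two balls by an edge if they collide at some time along the orbit of $z$. The connected components of this graph are the \emph{clusters} of $z$.
\end{definition}

\begin{definition}
The point $z$ is \emph{hyperbolic} if the $2n-2$ Lyapunov exponents of the flow transverse to the flow direction, on the energy surface, are all non-zero at $z$.
\end{definition}

For a set $A$ of balls we write $\xi_A=(\xi_a)_{a\in A}$. Shifting one cluster in time is always a neutral perturbation, and so is moving a ball that never meets another one. Our first result says that there are no others.

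\begin{Main}\label{thmA}
For every $d\ge2$ and $\mu$-almost every $z=(q,v)$,
$$\CN(z)=\{\xi:\ \xi_A\in\R v_A\text{ for every cluster $A$ with at least two balls}\}.$$
Almost every point that has a single cluster is hyperbolic.
\end{Main}

\begin{Main}\label{thmB}
For every $d\ge2$ and $\mu$-almost every $z$, the open regions of $P$ swept out over all times by two different clusters are disjoint. If $d=2$, then $\mu$-almost every point has a single cluster, and hence is hyperbolic.
\end{Main}

The standard theory of hyperbolic maps with singularities then gives the following.

\begin{MainCor}\label{corC}
For any number $N\ge2$ of disks in a convex polygon, $\mu$ has at most countably many ergodic components. They are hyperbolic SRB measures, and their basins cover almost all of the phase space.
\end{MainCor}

Two questions are left open. We do not prove that there is only one ergodic component. For $d\ge3$, we do not exclude a set of positive measure on which the gas separates forever as in Theorem~\ref{thmB}.

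\subsection{Overview}
In Section~\ref{sec-sheets} we show that a neutral vector spans, together with the orbit, a flat surface folded along the walls. The volume of the neutral set is absolutely continuous along these surfaces, and a strip of length $T$ and width $\eps$ is interrupted with probability $O(T\eps)$.

In Section~\ref{sec-A} we prove Theorem~\ref{thmA}. The estimate $O(T\eps)$ is critical, and a logarithmic truncation gains just enough to show that the volume is invariant under all translations of the surfaces. We then slide along a fold made by two touching balls. These two balls can never meet a third object during the slide. Since the box is bounded, they cannot move, and this determines the neutral space.

Section~\ref{sec-B} contains the proofs of Theorem~\ref{thmB} and Corollary~\ref{corC}. Throughout, $K$ denotes constants that depend only on the billiard.

\section{Flat sheets}\label{sec-sheets}

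\subsection{Neighborhood of the singular set}

\begin{lemma}\label{lem-vol}
For distinct walls $W_i,W_j,W_k$ and $\eta>0$:
\begin{enumerate}
\item $\mu\{g_i\le\eta,\ g_j\le\eta\}\le K\eta^2$;
\item $\mu\{g_i\le\eta,\ |dg_i(v)|\le\sqrt\eta\}\le K\eta^{3/2}$;
\item if $W_i$ is round, then $\mu\{g_i\le\eta,\ g_j\le\eta,\ g_k\le\eta\}=o(\eta^2)$ as $\eta\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two walls have independent gradients at their common points. This is clear if some ball is involved in only one of them. Otherwise they are two flat walls of the same ball. Their gradients are then dependent only for opposite parallel facets, in which case $g_i+g_j$ is a constant, positive because $Q^\circ\ne\emptyset$. Item (1) follows by compactness. Item (2) is the product of an estimate on positions and one on velocities.

For (3), use $g_i,g_j$ as two local coordinates. By compactness it suffices to show that $Q\cap W_i\cap W_j\cap W_k$ has measure zero in the manifold $W_i\cap W_j$. For this we check that the three gradients are independent at almost all of its points. They are independent if some ball is involved in exactly one of the three walls. If $W_i$ is the wall of the pair $a,b$, two cases remain.

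In the first, the other walls are those of the pairs $a,c$ and $b,c$. Dependence would put the centres of three mutually tangent balls on a line, which is impossible. In the second, the other walls are a flat wall of $a$ and a flat wall of $b$. Dependence then forces $q_a-q_b$ to be normal to a facet. Since $d\ge2$, this defines a null subset of $W_i\cap W_j$.
\end{proof}

\subsection{Construction of the sheets}
By a \emph{plane} we mean an oriented two-dimensional affine subspace of $\R^n$.

\begin{definition}
A plane $\Pi$ is \emph{neutral} for $W_i$ at $x\in\Pi\cap W_i$ if it is not tangent to $W_i$ at $x$ and $\Pi\cap W_i$ contains a line through $x$.
\end{definition}

For a flat wall this only asks for transversality. For the round wall of $a,b$, it means that the map $x\mapsto x_a-x_b$ sends $\Pi$ onto a line that crosses the sphere of radius $r_a+r_b$ transversally. So at a transverse collision, with $\xi\notin\R v$, condition \eqref{eq-neutral} says that the plane spanned by $v$ and $\xi$ is neutral.

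In both cases $W_i$ has the same tangent hyperplane $H$ at all points of the line in the definition. We call $H$ a \emph{mirror} of $\Pi$. A plane has at most two mirrors for each wall. If $\sigma$ is the reflection in $H$, then $\sigma\Pi$ is neutral along the same line, with the same mirror. By convexity, $g_i>0$ on the open side of $H$ into which $\nabla g_i$ points. The \emph{folding map} of $H$ is the identity on that side and $\sigma$ on the other.

\begin{definition}
A \emph{sheet} is a continuous map $\Phi$ from an open convex set $V\subset\R^2$ to $Q$ which, near each point $h\in V$, has one of the following forms.
\begin{enumerate}
\item It is an affine isometric embedding into $Q^\circ$.
\item The point $\Phi(h)$ lies on exactly one wall, and $\Phi$ is an affine isometry onto a plane neutral at $\Phi(h)$, followed by the folding map of the mirror.
\end{enumerate}
\end{definition}

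The points of the second kind form a locally finite family of disjoint chords of $V$, the \emph{folds}. A sheet is determined by its germ at any point off the folds. It maps each segment transverse to the folds to a piece of billiard orbit, along which its tangent vectors are transported by $O_t$ and satisfy \eqref{eq-neutral}.

A \emph{frame} is a triple $y=(q,v,\xi)$ with $q\in Q^\circ$ and $v,\xi$ orthonormal. We denote by $\Phi_y$ the sheet with germ $(t,s)\mapsto q+tv+s\xi$ at the origin, on any convex domain where it exists. If $\xi$ is neutral along a regular orbit segment, then folding at each collision defines $\Phi_y$ near the corresponding segment of the $t$-axis. The next lemma quantifies this.

\begin{lemma}\label{lem-strip}
Let $T\ge1$ and $\eps>0$. For all $z=(q,v)$ outside a set of $\mu$-measure at most $KT\eps$, and every unit vector $\xi\in\CN(z)\cap v^\perp$, the sheet $\Phi_{(q,v,\xi)}$ exists on $(-T,T)\times(-\eps,\eps)$.
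\end{lemma}

\begin{proof}
We may assume $\eps<1/4$. Let $c\ge2$ be such that $c-2$ bounds the Hessians of all the $g_i$ on $Q$. Put
$$B_1=\bigcup_{i\ne j}\{g_i\le c\eps,\ g_j\le c\eps\},\qquad
B_2=\bigcup_i\{g_i\le\eps,\ |dg_i(v)|\le\sqrt\eps\}.$$
An orbit that enters $B_1$ spends at least time $\eps$ in the set defined like $B_1$ with $c+1$ in place of $c$. By Lemma~\ref{lem-vol}(1) and the invariance of $\mu$, the orbits that meet $B_1$ during $[-T-2,T+2]$ have measure at most $KT\eps$.

Suppose that an orbit avoids $B_1$ during this interval, and meets the $i$-th part of $B_2$ during $[-T-1,T+1]$. For the next $\sqrt\eps$ units of time it satisfies $g_i\le c\eps$ and $|dg_i(v)|\le c\sqrt\eps$. Indeed, a collision with $W_i$ only changes the sign of $dg_i(v)$, and a first collision with another wall would occur in $B_1$. By Lemma~\ref{lem-vol}(2), these orbits have measure at most $KT\eps^{3/2}/\sqrt\eps$.

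Now take a regular orbit that avoids $B_1\cup B_2$ during $[-T-1,T+1]$. Let $I$ be a component of $\{t:g_i(q(t))\le\eps\}$ that meets $(-T,T)$. On $I\cap[-T-1,T+1]$ all other $g_j$ exceed $2\eps$, and $g_i(q(t))$ is a convex function whose slope exceeds $\sqrt\eps$ in absolute value. So $I$ has length less than $1$ and contains exactly one collision, which is with $W_i$.

On $I\times(-\eps,\eps)$, define $\Phi$ by folding the incoming plane in the mirror of this collision. Then $|\Phi(t,s)-q(t)|<\eps$, so no other wall is met, and $W_i$ is met exactly on the fold. For $t$ outside all such intervals, put $\Phi(t,s)=q(t)+s\xi(t)$, which lies in $Q^\circ$. At an endpoint $t$ of $I$, the segment $q(t)+s\xi(t)$, $|s|<\eps$, misses $W_i$ and hence misses the fold. So the two definitions agree near it.
\end{proof}

\subsection{An invariant measure on the sheets}
Define a measure $\nu$ on frames as follows. Take $z=(q,v)$ according to the restriction of $\mu$ to $\{\dim\CN\ge2\}$, and take $\xi$ uniformly in the unit sphere of $\CN(z)\cap v^\perp$. This measure has mass at most $1$, and it is invariant under
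$$\Psi_t(q,v,\xi)=(q(t),v(t),\xi(t)).$$

Let $\CG$ be the manifold of planes. A frame spans the plane $\Pi=q+\R v+\R\xi$, oriented by $(v,\xi)$. It is determined by $\Pi$, the point $q\in\Pi$ and the direction $\theta$ of $v$ in $\Pi$. For a measure $m$ on $\CG$, let $\widehat m$ be the measure on frames given by $dm(\Pi)\,d\!\area(q)\,d\theta$.

\begin{lemma}\label{lem-ac}
There is a finite measure $m$ on $\CG$ such that $\nu\ll\widehat m$.
\end{lemma}

\begin{proof}
For an integer $T\ge1$, consider the open set of points whose orbit is regular during $[-T,T]$, with no collision at times $\pm T$. Let $\CN_T(z)$ be the space of vectors that satisfy \eqref{eq-neutral} during $[-T,T]$. Locally it is the kernel of a matrix depending analytically on $z$. Hence its dimension is locally constant off a null set. Let $M_{T,k}$ be the set of frames such that $\dim\CN_T=k$ near $z$ and $\xi\in\CN_T(z)$. It is a smooth manifold. Since $\CN(z)=\CN_T(z)$ for all large $T$, the measure $\nu$ is absolutely continuous with respect to the sum of the volumes of these manifolds.

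If $y\in M_{T,k}$, then $\Phi_y$ exists near $[-T,T]\times\{0\}$. Segments close to this one are mapped to orbits along which the sheet is neutral. So all frames close to $y$ that span the same plane belong to $M_{T,k}$. Thus $M_{T,k}$ is smoothly foliated by open pieces of the fibres of the map $y\mapsto\Pi$. By Fubini's theorem, in a foliation box its volume is absolutely continuous with respect to $\widehat{m'}$, where $m'$ is the image in $\CG$ of the volume of a transversal. Take for $m$ a weighted sum of countably many such measures $m'$.
\end{proof}

The measure $m$ need not be preserved by reflections. We correct this with the extension of Maharam \cite{Ma}. Consider the equivalence relation on $\CG$ generated by $\Pi\sim\sigma\Pi$, where $\sigma$ is the reflection in a mirror of $\Pi$. It is Borel and its classes are countable. By \cite{FM}, we can enlarge $m$ so that the saturation of a null set is null, and there is then a Radon--Nikodym cocycle. This is a positive Borel function $D$ on pairs of equivalent planes such that, off a saturated null set, $D(\Pi,\Pi')D(\Pi',\Pi'')=D(\Pi,\Pi'')$, and
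$$m(\gamma B)=\int_B D(\Pi,\gamma\Pi)\,dm(\Pi)$$
for every Borel injection $\gamma:B\to\CG$ with $\gamma\Pi\sim\Pi$.

Let $f=d\nu/d\widehat m$. Let $\CZ$ be the space of pairs $(y,\tau)$, with $y$ a frame and $\tau>0$, endowed with the measure $\lambda=\widehat m\times d\tau$. Put
$$E=\{(y,\tau):\tau<f(y)\},\qquad u=\mathbf 1_E.$$
The restriction of $\lambda$ to $E$ projects to $\nu$. In particular $u\in L^2(\lambda)$.

Let $h\in\R^2$. Suppose that $\Phi_y$ exists near the segment $[0,h]$ and that $\Phi_y(h)\in Q^\circ$. Let $y'$ be the frame $(\Phi_y,\partial_t\Phi_y,\partial_s\Phi_y)(h)$, let $\Pi,\Pi'$ be the planes of $y,y'$, and define
$$T_h(y,\tau)=\big(y',\ \tau/D(\Pi,\Pi')\big).$$
These maps are Borel, since for a fixed pattern of folds all the conditions are semi-algebraic. They have the following properties.
\begin{enumerate}
\item[(a)] $T_h$ is a $\lambda$-preserving bijection from $\dom T_h$ onto $\dom T_{-h}$. Indeed, its inverse is $T_{-h}$. On each of countably many Borel pieces, it acts on frames as a translation inside $\Pi$ followed by an isometry that depends only on $\Pi$. So it multiplies $\widehat m$ by $D$, while it divides $d\tau$ by $D$.
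\item[(b)] $T_{h'}T_h=T_{h+h'}$ at almost every point whose sheet exists on a convex domain containing $0$, $h$ and $h+h'$.
\item[(c)] $u\circ T_{(t,0)}=u$ almost everywhere on $\dom T_{(t,0)}$. Indeed, $T_{(t,0)}$ acts on frames as $\Psi_t$, which preserves $\nu$. Hence $f(y)=f(y')D(\Pi,\Pi')$.
\end{enumerate}

\section{Proof of Theorem \ref{thmA}}\label{sec-A}

The central step is to extend property (c) to all directions.

\begin{proposition}\label{prop-main}
For every $h\in\R^2$ we have $u\circ T_h=u$ almost everywhere on $\dom T_h$.
\end{proposition}

\subsection{Fourier modes}
Norms are those of $L^2(\lambda)$. Define $U_hw=w\circ T_h$ on $\dom T_h$ and $U_hw=0$ elsewhere. These operators have norm at most $1$. They tend strongly to the identity as $h\to0$, because on functions supported away from the walls they are ordinary translations for small $h$.

Let $\CZ_\delta$ be the set of points whose sheet exists on the disk of radius $\delta$ about the origin. Suppose that $w$ vanishes outside $\CZ_\delta$ and that $|h|+|h'|<\delta$. Then $U_hw$ vanishes outside $\CZ_{\delta-|h|}$, and (a) and (b) give
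\begin{equation}\label{eq-local}
\|U_hw\|=\|w\|,\qquad U_{h'}U_hw=U_{h+h'}w.
\end{equation}

Rotating the pair $(v,\xi)$ by an angle $\theta$ preserves $\lambda$ and each $\CZ_\delta$. It defines a unitary operator $R_\theta$ with $R_\theta U_h=U_{e^{i\theta}h}R_\theta$, where we identify $\R^2$ with $\mathbb C$. We write $w=\sum_{l\in\Z}w_l$ for the orthogonal decomposition such that $R_\theta w_l=e^{il\theta}w_l$.

\begin{lemma}\label{lem-fourier}
Let $w\in L^2(\lambda)$ vanish outside some $\CZ_\delta$. Suppose that, for all small $t$ and $s$,
$$\|U_{(t,0)}w-w\|\le\alpha|t|,\qquad\|U_{(0,s)}w-w\|\le\beta|s|.$$
Then, for every $l\in\Z$ and $h\in\R^2$,
$$\|U_hw_l-w_l\|_{L^2(\dom T_h)}\le2|h|\sqrt{\alpha\beta}.$$
\end{lemma}

\begin{proof}
Call a function \emph{smooth} if it vanishes outside some $\CZ_\delta$ and $h\mapsto U_hw$ is a $C^\infty$ map into $L^2(\lambda)$ near $h=0$. Let $\varphi$ be a smooth probability density with small support. By \eqref{eq-local}, the function $\int\varphi(h)U_hw\,dh$ is smooth and satisfies the hypotheses with the same $\alpha,\beta$. It tends to $w$ as the support shrinks to $0$. So we may assume that $w$ is smooth.

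Let $X$ and $Y$ be the two partial derivatives of $h\mapsto U_h$ at $0$. The space of smooth functions is preserved by $X$, $Y$ and the projections $w\mapsto w_l$. By \eqref{eq-local}, $X$ and $Y$ commute and are skew-symmetric on it. Put $\eta_\pm=\frac12(X\mp iY)$. Then $R_\theta\eta_\pm=e^{\pm i\theta}\eta_\pm R_\theta$, so $\eta_\pm$ shifts the index $l$ by $\pm1$. Since the inner product of $Xw_l$ and $Yw_l$ is real,
$$e_l:=\|\eta_+w_l\|^2=\|\eta_-w_l\|^2=\tfrac14\big(\|Xw_l\|^2+\|Yw_l\|^2\big).$$
Moreover,
$$(Xw)_{l+1}=\eta_+w_l+\eta_-w_{l+2},\qquad (Yw)_{l+1}=i(\eta_+w_l-\eta_-w_{l+2}).$$
It follows that $e_l-e_{l+2}\le\|(Xw)_{l+1}\|\,\|(Yw)_{l+1}\|$. We have $e_l\to0$, because $\sum e_l=\|\eta_+w\|^2$. Summing over $l,l+2,\dots$ gives
$$e_l\le\|Xw\|\,\|Yw\|\le\alpha\beta.$$

On $\dom T_h$ we have $U_hw_l-w_l=\sum_{j<J}U_{jh/J}(U_{h/J}w_l-w_l)$ for every integer $J\ge1$. Letting $J\to\infty$, we bound its norm by $\|h_1Xw_l+h_2Yw_l\|\le2|h|\sqrt{e_l}$.
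\end{proof}

\subsection{Truncations}

\begin{proof}[Proof of Proposition \ref{prop-main}]
We construct functions $w$ that tend to $u$ and satisfy the hypotheses of Lemma~\ref{lem-fourier} with $\alpha\beta\to0$. The lemma then gives $U_hu_l=u_l$ on $\dom T_h$ for each $l$, and the proposition follows.

The order in which the constants are chosen matters. First fix a large $L\ge8$. For $\eps>0$ put
$$T=\frac1{L^3\eps},\qquad\omega=\sup_{|s|\le2\eps}\|U_{(0,s)}u-u\|.$$
As $\eps\to0$, we have $\omega\to0$, while $T\eps=L^{-3}$ stays fixed. Choose $\eps$ so small that $T\ge1$ and
\begin{equation}\label{eq-omega}
\omega\le\gamma,\qquad\text{where }\gamma^2=\frac{T\eps}{\log L}.
\end{equation}

Put $|h|_*=\max(|h_1|/T,\ |h_2|/\eps)$. Let $\rho(y,\tau)\in(0,\infty]$ be the supremum of the numbers $r$ such that $\Phi_y$ exists on $\{|h|_*<r\}$. Applying $T_h$ changes $\rho$ by at most $|h|_*$. By Lemma~\ref{lem-strip},
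\begin{equation}\label{eq-tail}
\lambda(E\cap\{\rho<r\})\le Kr^2\,T\eps\qquad\text{for all }r\ge1.
\end{equation}

Let $\chi$ equal $0$ where $\rho\le2$, equal $1$ where $\rho\ge2L$, and equal $\log(\rho/2)/\log L$ in between. Let $p=2/(\rho\log L)$ where $1\le\rho\le3L$, and $p=0$ elsewhere. Then $p\le1$, and
\begin{equation}\label{eq-chi}
|U_h\chi-\chi|\le|h|_*\,p\qquad\text{whenever }|h|_*\le1/4.
\end{equation}
Summing \eqref{eq-tail} over the dyadic values of $r$ gives
\begin{equation}\label{eq-log}
\|pu\|^2\le\frac{K}{(\log L)^2}\cdot T\eps\log L=K\gamma^2.
\end{equation}

Fix a smooth probability density $\varphi$ supported in $(-1,1)$, put $\varphi_\eps(s)=\varphi(s/\eps)/\eps$, and define
$$\bar u=\int\varphi_\eps(s)\,U_{(0,s)}u\,ds,\qquad w=\chi\bar u.$$
The function $w$ vanishes outside $\CZ_\eps$. Since $\|\bar u-u\|\le\omega$, the estimates \eqref{eq-omega}, \eqref{eq-tail} and \eqref{eq-log} give
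$$\|w-u\|\le\omega+KL^{-1/2}\le KL^{-1/2},\qquad\|p\bar u\|\le K\gamma.$$

For $|h|_*\le1/4$ write
$$U_hw-w=(U_h\chi)(U_h\bar u-\bar u)+(U_h\chi-\chi)\bar u.$$
By \eqref{eq-chi}, the second term has norm at most $K\gamma|h|_*$. The first term is supported in $\{\rho>7/4\}$, where property (b) applies to all the translations involved. If $h=(t,0)$, it vanishes by (c). If $h=(0,s')$, then on that set
$$U_h\bar u-\bar u=\int\big(\varphi_\eps(s-s')-\varphi_\eps(s)\big)\big(U_{(0,s)}u-u\big)\,ds,$$
whose norm is at most $K\omega|s'|/\eps$.

So Lemma~\ref{lem-fourier} applies with $\alpha=K\gamma/T$ and $\beta=K\gamma/\eps$, and
$$\alpha\beta\le\frac{K\gamma^2}{T\eps}=\frac K{\log L}.$$
It remains to let $L\to\infty$.
\end{proof}

\subsection{Cells and corners}
A \emph{cell} is a pair $(\Pi,C)$, where $C$ is a connected component of $\Pi\cap Q^\circ$. An \emph{edge} of this cell on $W_i$ is a maximal open segment of $\partial C\cap W_i$ that meets no other wall and along which $\Pi$ is neutral for $W_i$. Edges are bounded, and a cell has finitely many of them. Across each edge there is a \emph{neighboring} cell $(\sigma\Pi,C')$, where $\sigma$ is the reflection in the mirror.

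Proposition~\ref{prop-main} says that $f(y)=f(y')D(\Pi,\Pi')$ for every translation. Apply this, together with Fubini's theorem, to translations that stay in a cell. We find that, almost everywhere, $f$ depends only on the cell and on the direction $\theta$. Put $F(\Pi,C)=\int f\,d\theta$, and let $\kappa$ be the measure on cells with density $F$ with respect to $m$ times counting measure. Then, for Borel sets $B\subset Q$,
\begin{equation}\label{eq-kappa}
\int\area(C\cap B)\,d\kappa=\nu\{q\in B\}\le\mu\{q\in B\}.
\end{equation}

Translations across an edge give $F(\Pi,C)=F(\sigma\Pi,C')D(\Pi,\sigma\Pi)$. So passing to the neighboring cell preserves the measure $\kappa\times\text{counting}$ on pairs (cell, edge). In particular, a property of $\kappa$-almost every cell also holds for all the neighbors of $\kappa$-almost every cell.

\begin{lemma}\label{lem-boundary}
For $\kappa$-almost every cell the following holds. If $x\in\partial C$ lies on exactly one wall $W_i$, and $\Pi$ is not tangent to $W_i$ at $x$, then $\Pi$ is neutral for $W_i$ at $x$.
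\end{lemma}

\begin{proof}
For almost every cell there is a direction $v$ such that, for almost every $q\in C$, the orbit of $(q,v)$ is regular and the vectors of $\Pi$ are neutral for it. This is where we use that $f$ is constant on cells.

If the conclusion fails at $x$, then $W_i$ is round and $\partial C$ is an arc of an ellipse near $x$. Some subarc is transverse to $v$. For an open set of points $q\in C$, the next or the previous collision of $(q,v)$ takes place on this subarc. That collision violates \eqref{eq-neutral}.
\end{proof}

From now on we fix two balls $a,b$, we let $W_i$ be their round wall, and we write $\pi x=x_a-x_b$. An \emph{oriented edge} is a cell together with one of its edges on $W_i$ and a unit vector $e$ tangent to that edge. Note that $\pi e=0$, that is, $e_a=e_b$. Let $\kappa_i$ be the measure $\kappa\times\text{counting}$ on oriented edges.

\begin{lemma}\label{lem-corner}
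The measure $\kappa_i$ is finite. The terminal point $x$ of almost every oriented edge lies on exactly one other wall $W_j$. This wall is transverse to $e$, the plane is neutral for it at $x$, and it involves neither $a$ nor $b$.
\end{lemma}

\begin{proof}
By \eqref{eq-kappa}, Lemma~\ref{lem-vol} and Fatou's lemma, for distinct $i,j,k$,
\begin{gather}
\int\liminf_{\eta\to0}\eta^{-2}\area\big(C\cap\{g_i,g_j\le\eta\}\big)\,d\kappa<\infty,\label{eq-two}\\
\liminf_{\eta\to0}\eta^{-2}\area\big(C\cap\{g_i,g_j,g_k\le\eta\}\big)=0\quad\text{for $\kappa$-almost every cell.}\label{eq-three}
\end{gather}

\emph{The corner is simple.} The whole line of the edge lies in $W_i$, so some other wall passes through $x$. For each such wall $W_j$, the function $g_j(x-te)$ is positive for small $t>0$, and it vanishes at $t=0$ to order one or two. Let $e^\perp$ be the unit normal to the edge in $\Pi$ that points into $C$. For small $t>0$, the cell contains the points
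$$x-te+se^\perp,\qquad 0<s<\min_{j\ne i}g_j(x-te).$$
Suppose that some $g_j$ vanishes to order two. Taking $t<c\sqrt\eta$ and $s<ct^2$, with $c>0$ small, we get a subset of $C\cap\{g_i,g_j\le\eta\}$ with area of order $\eta^{3/2}$. This is excluded by \eqref{eq-two}. So all these walls are transverse to $e$. Taking $t<c\eta$ and $s<ct$, we get a set with area of order $\eta^2$ on which $g_i$ and all these $g_j$ are at most $\eta$. By \eqref{eq-three}, there is only one such wall $W_j$.

Near $x$ the cell is therefore a wedge with one side on $W_i$ and one on $W_j$. By Lemma~\ref{lem-boundary}, the second side is part of an edge, so $\Pi$ is neutral for $W_j$ at $x$. The gradients of $g_i$ and $g_j$ have norm one. So the wedge contributes at least $(1+o(1))\eta^2$ to the area in \eqref{eq-two}. Distinct oriented edges of a cell end in distinct wedges. Hence $\kappa_i$ is finite.

\emph{The wall $W_j$ involves neither ball.} Let $e'$ be the direction of the edge on $W_j$. Let $n_j=\nabla g_j(x)$, and let $\sigma$ be the reflection in the mirror; we use the same letter for its linear part. The function $g_i$ has non-zero derivative in the direction $e'$, which is common to $\Pi$ and $\sigma\Pi$. So the neighboring cell in $\sigma\Pi$ is also a wedge near $x$, with one side on $W_i$. Lemma~\ref{lem-boundary}, applied to that cell, shows that $\pi(\sigma\Pi)$ is a line. Thus $\pi\sigma e$ is a multiple of $\pi\sigma e'=\pi e'\ne0$. But
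$$\pi\sigma e=-2\langle e,n_j\rangle\,\pi n_j,\qquad\langle e,n_j\rangle\ne0.$$

Suppose that $W_j$ involves $a$; the case of $b$ is symmetric. Then it does not involve $b$, and $\pi n_j=(n_j)_a\neq0$. As $\pi\Pi$ is a line with direction $\pi e'$, every frame $(q,v,\xi)$ in the cell satisfies
\begin{equation}\label{eq-parallel}
v_a-v_b\in\R\,(n_j)_a.
\end{equation}
If $W_j$ is flat, then $(n_j)_a$ is normal to a facet of $P$. If $W_j$ is the wall of $a$ and a third ball $c$, then $(n_j)_a$ is parallel to $x_a-x_c$. Because $\Pi$ is neutral for $W_j$, when $v_a\neq v_c$ this vector is one of the two points where the line $q_a-q_c+\R(v_a-v_c)$ meets the sphere of radius $r_a+r_c$.

In either case $(n_j)_a$ has one of finitely many directions, which are determined by $(q,v)$ without reference to $v_b$. Since $d\ge2$, condition \eqref{eq-parallel} puts $(q,v)$ in a fixed $\mu$-null set. So the cells in question have $\kappa$-measure zero.
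\end{proof}

\begin{lemma}\label{lem-still}
For $\kappa_i$-almost every oriented edge, $e_a=e_b=0$.
\end{lemma}

\begin{proof}
Let $x$, $W_j$ and $\sigma$ be as in Lemma~\ref{lem-corner}. The reflection $\sigma$ does not change the coordinates of $a$ and $b$. So the neighboring cell across $W_j$ has an edge on $W_i$ that starts at $x$ with direction $\sigma e$, and $(\sigma e)_a=e_a$. Call it the \emph{successor} of the given oriented edge.

The successor map is invertible almost everywhere, as one sees by reversing orientations. It preserves the finite measure $\kappa_i$. Consider the bounded function $x_a\cdot e_a$, where $x$ is the terminal point. On passing to the successor, it increases by $\ell\,|e_a|^2$, where $\ell>0$ is the length of the successor. The increase has integral zero. Hence $e_a=0$ almost everywhere, and $e_b=e_a$.
\end{proof}

\subsection{Neutral spaces and Lyapunov exponents}
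The measure $\nu$ is $\Psi_t$-invariant. So for $\nu$-almost every frame, every collision of two balls $a,b$ along the orbit takes place on an edge to which Lemma~\ref{lem-still} applies. At such a collision, write $\xi_a-\xi_b=\alpha(v_a-v_b)$. The edge is parallel to $\xi-\alpha v$. Therefore
\begin{equation}\label{eq-advance}
\xi_a=\alpha v_a\quad\text{and}\quad\xi_b=\alpha v_b,
\end{equation}
both before and after the collision. The vectors $\xi$ that satisfy \eqref{eq-advance} for some $\alpha$ form a linear space containing $v$. So, for $\mu$-almost every $z$, the relation \eqref{eq-advance} holds for all $\xi\in\CN(z)$.

The relation $\xi_a=\alpha v_a$ persists through collisions of $a$ with $\partial P$. Almost surely $v_a(t)$ never vanishes. So $\alpha$ has the same value at all collisions of $a$ with other balls, and hence at all collisions between balls of one cluster. This proves one inclusion in the formula for $\CN(z)$. The other is immediate.

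Now restrict to the invariant set of points with a single cluster. There $\CN(z)=\R v$ almost everywhere. We recall the standard description of the derivative \cite{SC}. It acts symplectically on pairs $(\delta q,\delta v)\in v^\perp\times v^\perp$. A free flight of length $t$ maps such a pair to $(\delta q+t\,\delta v,\delta v)$. A collision with reflection $O$ and angle of incidence $\phi$ maps it to
$$\big(O\,\delta q,\ O(\delta v+B\,\delta q)\big).$$
Here $B$ is symmetric and non-negative, and $\|B\|\le K/\cos\phi$. It is zero at a flat wall, and at a round wall its kernel is defined by \eqref{eq-neutral}. The collision measure is finite and has density $\cos\phi$. So the logarithm of the norm of the derivative of the time-one map is integrable.

The form $\langle\delta q,\delta v\rangle$ never decreases. If it is constant during $[-T,T]$, then $\delta v=0$ and $\delta q\in\CN_T(z)\cap v^\perp$. For almost every $z$ this space is zero when $T$ is large. By Poincar\'e recurrence, at almost every point some forward iterate increases the form strictly on every non-zero vector. Wojtkowski's theorem \cite{Wo} states that a log-integrable symplectic cocycle which never decreases this form, and almost surely increases it strictly after some time, has only non-zero Lyapunov exponents. This completes the proof of Theorem~\ref{thmA}. \qed

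\section{Proof of Theorem \ref{thmB}}\label{sec-B}

\subsection{Separation of clusters}
Fix a partition of the balls into two non-empty sets $A$ and $A'$. Let $M$ and $M'$ be the unit-speed phase spaces of these two groups, each alone in $P$. Their flows define a measure-preserving action of $\R^2$ on $M\times M'$. Let $\mathcal O\subset M\times M'$ be the open set where a ball of $A$ overlaps a ball of $A'$.

Write the velocity of the full system as $(\cos\vartheta\;v,\ \sin\vartheta\;v')$. In these variables $\mu$ is absolutely continuous with respect to the product measure on $M\times M'\times(0,\pi/2)$. If no ball of $A$ ever collides with a ball of $A'$, then the orbit under the line $\R(\cos\vartheta,\sin\vartheta)$ avoids $\mathcal O$.

We now use an argument of Pugh and Shub \cite{PS}. The spectral measure of $\mathbf 1_{\mathcal O}$, restricted to $\R^2\setminus\{0\}$, gives positive mass to at most countably many lines through the origin. So, for all but countably many $\vartheta$, the time average of $\mathbf 1_{\mathcal O}$ along the line equals its conditional expectation $G$ on the $\R^2$-invariant sets.

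For such $\vartheta$, almost every point whose orbit under the line avoids $\mathcal O$ belongs to $\{G=0\}$. This set is $\R^2$-invariant and meets $\mathcal O$ in a null set. So almost every point of it lies outside $\mathcal O$ for almost all pairs of times. Positions depend continuously on time and overlapping is an open condition, so the same holds for all pairs of times.

Thus no ball of $A$, at any time, overlaps a ball of $A'$, at any other time. There are finitely many partitions, so the first assertion of Theorem~\ref{thmB} follows.

\subsection{The planar case}

\begin{lemma}\label{lem-normals}
For almost every $z$ and every cluster $A$ of $z$, the inward normals of the facets hit by the balls of $A$ lie in no half-space $\{x:x\cdot e\ge0\}$, $e\neq0$.
\end{lemma}

\begin{proof}
For each of the finitely many sets of facets whose normals lie in such a half-space, fix a corresponding vector $e$. Suppose that $A$ hits only facets in this set. Then $\sum_{a\in A}m_a\,v_a(t)\cdot e$ is non-decreasing on $\R$. Its primitive $\sum_{a\in A}m_a\,q_a(t)\cdot e$ is bounded, so it vanishes identically. Its vanishing at $t=0$ defines a null set.
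\end{proof}

Let $d=2$. Take a point for which Lemma~\ref{lem-normals} and the first assertion of Theorem~\ref{thmB} hold, and suppose that it has two distinct clusters $A$ and $A'$. Let $\Gamma\subset P$ be the union of:
\begin{enumerate}
\item the paths of the centres of the disks of $A$;
\item the segments joining two of these centres at each collision of the two disks;
\item the radii ending at the points where these disks hit $\partial P$.
\end{enumerate}
Define $\Gamma'$ in the same way from $A'$. Both sets are path connected.

They are also disjoint. A point of $\Gamma$ is interior to a disk of $A$ at some time, or is the contact point of two such disks, or is the contact point of such a disk with a side of $P$. In each case, any closed disk contained in $P$ that contains this point overlaps one of these disks. But every point of $\Gamma'$ lies in a closed disk of $A'$ at some time.

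Choose one contact point of $\Gamma$ on each side hit by $A$. These points cut $\partial P$ into arcs. By Lemma~\ref{lem-normals}, the normal turns by less than $\pi$ along each arc. By the same lemma applied to $A'$, the contact points of $\Gamma'$ do not all lie in one arc. Join two of them that lie in different arcs by a path in $\Gamma'$. Join the two endpoints of one of these arcs by a path in $\Gamma$. The two paths lie in $P$ and their endpoints alternate on $\partial P$, so they meet. This contradicts $\Gamma\cap\Gamma'=\emptyset$.

Hence almost every point has a single cluster, and it is hyperbolic by Theorem~\ref{thmA}. This completes the proof of Theorem~\ref{thmB}. \qed

\subsection{The SRB measures}
We finally deduce Corollary~\ref{corC}. The collision map is semi-algebraic. It is analytic off a bounded semi-algebraic set of positive codimension, and it preserves a finite smooth measure. The $\delta$-neighborhood of this singular set has measure $O(\delta)$. By the \L ojasiewicz inequality, the first two derivatives of the map and of its inverse are bounded by a negative power of the distance to the singular set. These are the hypotheses of Katok and Strelcyn \cite{KS}.

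Their theory gives absolutely continuous stable and unstable laminations. It also shows that the set where all exponents are non-zero is, up to a null set, a countable union of ergodic components of positive measure; see also \cite{SC}. By Theorem~\ref{thmB} this set has full measure. Each component determines an ergodic component of the flow. The normalized restriction of $\mu$ to it is hyperbolic and has absolutely continuous conditional measures on unstable manifolds, so it is an SRB measure. By Birkhoff's theorem, its basin contains almost all of the component. \qed

\begin{thebibliography}{99}

\bibitem{ABV} J.~F. Alves, C. Bonatti and M. Viana. SRB measures for partially hyperbolic systems whose central direction is mostly expanding. \emph{Invent. Math.} 140 (2000), 351--398.

\bibitem{AL} J.~F. Alves and R. Leplaideur. SRB measures for almost Axiom A diffeomorphisms. arXiv:1301.4637.

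\bibitem{BB} S. Ben Ovadia and D. Burguet. Generalized $u$-Gibbs measures for $C^\infty$ diffeomorphisms. arXiv:2506.18238.

\bibitem{Bu} D. Burguet. SRB measures for $C^\infty$ surface diffeomorphisms. arXiv:2111.06651.

\bibitem{CFS} I.~P. Cornfeld, S.~V. Fomin and Ya.~G. Sinai. \emph{Ergodic Theory}. Springer, 1982.

\bibitem{FM} J. Feldman and C.~C. Moore. Ergodic equivalence relations, cohomology, and von Neumann algebras I. \emph{Trans. Amer. Math. Soc.} 234 (1977), 289--324.

\bibitem{FoM} G. Forni and N. Moll. Cohomological equation for geodesic flows on flat surfaces. Preprint, 2025.

\bibitem{GK} V. Guillemin and D. Kazhdan. Some inverse spectral results for negatively curved 2-manifolds. \emph{Topology} 19 (1980), 301--312.

\bibitem{KS} A. Katok and J.-M. Strelcyn, with F. Ledrappier and F. Przytycki. \emph{Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities}. Lecture Notes in Math. 1222, Springer, 1986.

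\bibitem{KSS} A. Kr\'amli, N. Sim\'anyi and D. Sz\'asz. A ``transversal'' fundamental theorem for semi-dispersing billiards. \emph{Comm. Math. Phys.} 129 (1990), 535--560.

\bibitem{Le} T. Lefeuvre. On the singular set of the geodesic flow on nonpositively curved surfaces. arXiv:2610.16612.

\bibitem{Ma} D. Maharam. Incompressible transformations. \emph{Fund. Math.} 56 (1964), 35--50.

\bibitem{OA} OpenAI. Ergodicity of triangular billiards with an irrational angle. Preprint, September 2026, github.com/openai/math.

\bibitem{PS} C. Pugh and M. Shub. Ergodic elements of ergodic actions. \emph{Compositio Math.} 23 (1971), 115--122.

\bibitem{RRW} F. Rodriguez Hertz, J. Rodriguez Hertz and W. Wu. Ergodicity of the geodesic flow on nonpositively curved surfaces. arXiv:2610.27697.

\bibitem{S99} N. Sim\'anyi. Ergodicity of hard spheres in a box. \emph{Ergodic Theory Dynam. Systems} 19 (1999), 741--766.

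\bibitem{S02} N. Sim\'anyi. The complete hyperbolicity of cylindric billiards. \emph{Ergodic Theory Dynam. Systems} 22 (2002), 281--302.

\bibitem{S13} N. Sim\'anyi. Singularities and non-hyperbolic manifolds do not coincide. \emph{Nonlinearity} 26 (2013), 1703--1717.

\bibitem{SS} N. Sim\'anyi and D. Sz\'asz. Hard ball systems are completely hyperbolic. \emph{Ann. of Math.} 149 (1999), 35--96.

\bibitem{Si} Ya.~G. Sinai. Dynamical systems with elastic reflections. \emph{Russian Math. Surveys} 25:2 (1970), 137--189.

\bibitem{SC} Ya.~G. Sinai and N.~I. Chernov. Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls. \emph{Russian Math. Surveys} 42:3 (1987), 181--207.

\bibitem{Wo} M. Wojtkowski. Invariant families of cones and Lyapunov exponents. \emph{Ergodic Theory Dynam. Systems} 5 (1985), 145--161.

\end{thebibliography}

\end{document}
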